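\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{xcolor}
\usepackage[colorlinks=true,linkcolor=blue!50!black,citecolor=blue!50!black,urlcolor=blue!50!black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\Li}{\mathcal L}
\newcommand{\1}{\mathbf 1}
\newcommand{\NL}{N_L}
\newcommand{\NR}{N_R}
\newcommand{\chif}{\chi_f}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
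\title{A sharp Shearer bound for degenerate triangle-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Shearer's theorem of 1983 determines, up to a factor of $2$, the smallest independence ratio of a triangle-free graph of given average degree. We obtain the exact leading constant when the average degree is replaced by the degeneracy. Let $G$ be a $d$-degenerate triangle-free graph on $n$ vertices.
\begin{itemize}
\item[(i)] We prove that $\alpha(G)\ge(1-o(1))n\log d/d$. This is twice the bound that Shearer's theorem gives in terms of $d$.
\item[(ii)] If $G$ has maximum degree at most $d^{1+o(1)}$, then $\chif(G)\le(1+o(1))d/\log d$. This confirms a conjecture of Martinsson and Steiner for such graphs.
\item[(iii)] If moreover $\log n\le d^{o(1)}$, then the same bound holds for the list chromatic number.
\end{itemize}
The constant $1$ is best possible in all three statements.
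\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

How large an independent set must a sparse triangle-free graph contain? Ajtai, Koml\'os, and Szemer\'edi~\cite{AKS80} found the order of magnitude. Shearer~\cite{Shearer} then proved that every triangle-free graph $G$ with $n$ vertices and average degree $D$ satisfies
\begin{equation}\label{eq:shearer}
\alpha(G)\ge(1-o(1))\frac{n\log D}{D}.
\end{equation}
Random regular graphs show that the constant $1$ cannot be raised above $2$~\cite{Bollobas}, and this gap has remained open since. The same gap appears in coloring. Sharpening a theorem of Johansson~\cite{Johansson}, Molloy~\cite{Molloy} proved that triangle-free graphs of maximum degree $\Delta$ have list chromatic number at most $(1+o(1))\Delta/\log\Delta$, and the best known examples need half as many colors.

Recently, attention has turned to a third measure of sparsity. A graph is \emph{$d$-degenerate} if its vertices can be ordered so that no vertex has more than $d$ earlier neighbors. Degeneracy alone does not help with ordinary coloring, as there are $d$-degenerate triangle-free graphs of chromatic number $d+1$; see~\cite{AKS99}. It does help with the \emph{fractional chromatic number} $\chif(G)$, the least $k$ such that some random independent set contains each vertex with probability at least $1/k$. Note that $\alpha(G)\ge|V(G)|/\chif(G)$. Proving a conjecture of Harris~\cite{Harris}, Martinsson and Steiner~\cite{MS} showed that $\chif(G)\le(4+o(1))d/\log d$ for every $d$-degenerate triangle-free graph $G$. They also proposed the optimal constant.

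\begin{conjecture}[Martinsson--Steiner]\label{conj:MS}
Every $d$-degenerate triangle-free graph $G$ satisfies $\chif(G)\le(1+o(1))d/\log d$.
\end{conjecture}

We prove the independence bound predicted by this conjecture for all $d$-degenerate triangle-free graphs. We prove the conjecture itself when the maximum degree is $d^{1+o(1)}$, and we obtain its list coloring form when the graph is also not too large.

\subsection{The independence number}

Our main result is the following.

\begin{theorem}\label{thm:alpha}
For every $\eps>0$ and all sufficiently large $d$, every $d$-degenerate triangle-free graph $G$ on $n$ vertices satisfies
\[
\alpha(G)\ge(1-\eps)\frac{n\log d}{d}.
\]
\end{theorem}

A $d$-degenerate graph may have average degree close to $2d$, so~\eqref{eq:shearer} gives this bound with the constant $1/2$. To our knowledge, no better constant was known. The constant $1$ is optimal.

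\begin{proposition}\label{prop:sharp}
For every integer $g\ge3$ and all sufficiently large $d$, there is a $d$-degenerate graph $G$ of girth greater than $g$ and maximum degree at most $2d$, with $n\le d^{g+2}$ vertices, such that $\alpha(G)\le(1+o(1))n\log d/d$.
\end{proposition}

Thus the infimum of $\alpha(G)/|V(G)|$ over $d$-degenerate triangle-free graphs is $(1+o(1))\log d/d$. The corresponding lower bound for the fractional chromatic number is due to Allen, Dhawan, and Noel~\cite[Theorem~1.4]{ADN}.

\subsection{Fractional coloring}

Theorem~\ref{thm:alpha} follows from the next result by deleting the few vertices of large degree.

\begin{theorem}\label{thm:fractional}
For every $\eps>0$ there is $c>0$ such that, for all sufficiently large $d$, every $d$-degenerate triangle-free graph $G$ of maximum degree at most $d^{1+c}$ satisfies
\[
\chif(G)\le(1+\eps)\frac{d}{\log d}.
\]
\end{theorem}

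Earlier work reached the constant $1$ by forbidding bipartite subgraphs. Allen, Dhawan, and Noel~\cite{ADN} did so for $C_4$-free graphs, and Kuang, Lin, and Wang~\cite{KLW} for $K_{t,t}$-free graphs. For triangle-free graphs, the constant $4$ was lowered to $2.85$ in~\cite{KLW}. Even for maximum degree $2d$, where Molloy's theorem applies directly, the best previous constant was $2$.

Our starting point is the weighted procedure of Martinsson and Steiner~\cite{MS}, in the form used in~\cite{ADN}. Vertices are selected in order, with probability equal to their current weight. A vertex loses its weight when an earlier neighbor is selected, and its weight is increased in compensation otherwise. The procedure fails at $v$ if the weight of $v$ grows too large, which happens when its earlier neighbors have total weight above $\log d$. We study this total under the change of measure of Kuang, Lin, and Wang~\cite[Section~3.2]{KLW}. We also use their idea of skipping a vertex whose later neighbors have too much weight~\cite[Section~5.2]{KLW}. The total has the right mean, but in a triangle-free graph it need not be concentrated: a large group of neighbors of $v$ may share much of its history, and so rise and fall together.

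The new ingredient is a way of removing such groups. We record the correlation that each pair of vertices has accumulated. When $v$ faces a large correlated group, we withhold its compensation and pay it instead as one large sum, on a rare event that also wipes out the group. We call this event a \emph{boost}. Typically $v$ needs only boundedly many boosts. A boost creates new correlations of its own, and we make these harmless by choosing its size at random from many dyadic scales. The remaining neighbors of $v$ are then controlled by an exponential supermartingale.

\subsection{List coloring}

Running one copy of the procedure for each color gives a bound on the list chromatic number $\chi_\ell$.

\begin{theorem}\label{thm:list}
For every $\eps>0$ there is $c>0$ such that, for all sufficiently large $d$, every $d$-degenerate triangle-free graph $G$ with maximum degree at most $d^{1+c}$ and at most $\exp(d^c)$ vertices satisfies $\chi_\ell(G)\le(1+\eps)d/\log d$.
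\end{theorem}

Brada\v{c}, Fox, Steiner, Sudakov, and Zhang~\cite{BFSSZ} proved that $\chi(G)=O(d/\log(d/\log n))$ for $d$-degenerate triangle-free graphs on $n$ vertices, when $\log n$ is at most a small multiple of $d$. They make no assumption on the maximum degree. Theorem~\ref{thm:list} supplies the leading constant in its range. By Proposition~\ref{prop:sharp}, both Theorem~\ref{thm:fractional} and Theorem~\ref{thm:list} are asymptotically sharp.

\medskip
\noindent
\textbf{Organization.}
Section~\ref{sec:prelim} fixes notation and records two inequalities. Section~\ref{sec:sampler} defines the sampling procedure, and Section~\ref{sec:main} uses it to prove Theorems~\ref{thm:alpha} and~\ref{thm:fractional}. Theorem~\ref{thm:list} is proved in Section~\ref{sec:list}, and Proposition~\ref{prop:sharp} in Section~\ref{sec:sharp}. Section~\ref{sec:remarks} contains an extension and an open question.

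\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and $\log$ is the natural logarithm. We label the vertices of a $d$-degenerate graph by $1,\ldots,n$ in a degeneracy ordering. The sets of earlier and later neighbors of $v$ are denoted by $\NL(v)$ and $\NR(v)$, so $|\NL(v)|\le d$. All probability spaces below are finite.

We use the following form of the Chernoff bound. If $X$ is a sum of independent indicator variables and $\E X\le\mu$, then for $t>0$,
\begin{equation}\label{eq:chernoff}
\Pp(X\ge\mu+t)\le\exp\left(-\frac{t^2}{2(\mu+t)}\right).
\end{equation}

Our supermartingale is built from the partition function in the next lemma.

\begin{lemma}\label{lem:gas}
Let $U$ be a finite set. Let $z_u\ge0$ for $u\in U$, and let $\gamma(u,w)=\gamma(w,u)\in[0,1]$ for distinct $u,w\in U$. For $T\subseteq U$, put
\[
W(T)=\prod_{u\in T}z_u\prod_{\{u,w\}\subseteq T}\gamma(u,w),
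\qquad
Z(T)=\sum_{T'\subseteq T}W(T').
\]
Then $Z(U)\le\exp(\sum_{u\in U}z_u)$. Moreover, for every $x\in U$,
\[
Z(U)\ge Z(U\setminus\{x\})\Bigl(1+z_x\Bigl(1-\sum_{u\ne x}z_u(1-\gamma(x,u))\Bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
The first bound follows from $Z(U)\le\prod_u(1+z_u)$. For the second, let $U'=U\setminus\{x\}$. Then
\[
Z(U)-Z(U')=z_x\sum_{T\subseteq U'}W(T)\prod_{u\in T}\gamma(x,u)
\ge z_x\sum_{T\subseteq U'}W(T)\Bigl(1-\sum_{u\in T}(1-\gamma(x,u))\Bigr).
\]
For $u\in T$ we have $W(T)\le z_uW(T\setminus\{u\})$. Hence the sets $T\subseteq U'$ containing a given $u$ have total weight at most $z_uZ(U')$, and the bound follows.
\end{proof}

\section{Independent set sampling}\label{sec:sampler}

Throughout Sections~\ref{sec:sampler}--\ref{sec:list}, we fix $0<\eps\le1/100$ such that $1/\eps$ is an integer, and we set
\begin{equation}\label{eq:constants}
\delta=\frac{\eps^3}{2},\qquad r=2\eps^{-4},\qquad m=16\eps^{-7},\qquad c=\frac{\eps^5}{8}.
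\end{equation}
We assume that $d$ is large in terms of $\eps$, and that $G$ is a $d$-degenerate triangle-free graph of maximum degree at most $d^{1+c}$. Write $L=\log d$, and let
\begin{equation}\label{eq:parameters}
\beta=(1-6\eps)\frac Ld,\qquad h=d^{-\eps},\qquad M=\frac{d^cL}{\eps},\qquad B_j=2^jd^{2c}\quad(1\le j\le m).
\end{equation}

\subsection{The sampling procedure}

The \emph{state} of the procedure consists of a weight $p(u)\ge0$ and a counter $b(u)\in\{0,\ldots,r\}$ for each vertex $u$, together with a number $\gamma(u,w)=\gamma(w,u)\in(0,1]$ for each pair of distinct vertices. We regard $1-\gamma(u,w)$ as the correlation between $u$ and $w$.

Step $x$ processes the vertex $x$. The following quantities are computed from the state just before that step. Let
\[
\bar q_x=
\begin{cases}
p(x)&\text{if }p(x)\le h\text{ and }\sum_{u\in\NR(x)}p(u)\le M,\\
0&\text{otherwise.}
\end{cases}
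\]
For $v\in\NR(x)$, let
\[
\sigma(x,v)=\sum_{u\in\NL(v),\ u>x}p(u)(1-\gamma(x,u)).
\]
This measures the weight of the unprocessed earlier neighbors of $v$ that are correlated with $x$. Finally, let
\[
H_x=\{v\in\NR(x):\sigma(x,v)>\delta L\text{ and }b(v)<r\}.
\]

Step $x$ has a \emph{rate} $q=q_x\in[0,\bar q_x]$, which may be any function of the outcomes of the earlier steps. For Theorem~\ref{thm:fractional} we take $q_x=\bar q_x$; smaller rates are needed only in Section~\ref{sec:list}. The outcome of the step is \emph{select}, \emph{pass}, or a \emph{boost} of some level $j\in\{1,\ldots,m\}$. It determines a \emph{multiplier} for each vertex $u>x$, as follows.
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|ccc}
&\text{select}&\text{pass}&\text{boost of level }j\\\hline
u\in\NR(x)\setminus H_x&0&(1-q)^{-1}&(1-q)^{-1}\\
u\in H_x&0&1&B_j\\
u\notin\NR(x)&1&1&\gamma(x,u)
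\end{array}
\end{equation}

\medskip
\begin{algorithm}[H]
\caption{Sampling with boosts}\label{alg:main}
\KwIn{The ordered graph $G$ and a rule for choosing the rates.}
\KwOut{An independent set $I$.}
$I\gets\varnothing$; $p(u)\gets\beta$, $b(u)\gets0$, $\gamma(u,w)\gets1$ for all $u$ and all $w\ne u$\;
\For{$x=1,\ldots,n$}{
  Compute $\bar q_x$ and $H_x$, and take the rate $q\in[0,\bar q_x]$ given by the rule\;
  Draw the outcome: select with probability $q$, a boost of level $j$ with probability $\pi_j=q/(m(B_j-1))$ for $1\le j\le m$, and pass otherwise\;
  \If{the outcome is select}{$I\gets I\cup\{x\}$\;}
  For every $u>x$, multiply $p(u)$ by its multiplier in~\eqref{eq:table}\;
  $\gamma(u,w)\gets(1-q)\gamma(u,w)$ for all distinct $u,w\in\NR(x)$\;
  \If{the outcome is a boost}{
    $\gamma(u,w)\gets1$ for all distinct $u,w\in H_x$\;
    $b(u)\gets b(u)+1$ for all $u\in H_x$\;
  }
}
\end{algorithm}
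\medskip

We write $p_x,b_x,\gamma_x$ for the state after step $x$, and $\F_x$ for the $\sigma$-algebra generated by the first $x$ outcomes. When discussing a single step, we use unmarked letters for values before the step and primes for values after it.

The boost probabilities satisfy
\begin{equation}\label{eq:pi}
\pi_j\le\frac{2q}{mB_j},\qquad\sum_{j=1}^m\pi_j\le d^{-2c}q,\qquad\sum_{j=1}^m\pi_jB_j\ge q.
\end{equation}
Since $q\le h$, the outcome is well defined. If $x$ is selected, then its later neighbors have weight $0$ from then on, so $I$ is independent. Also $\Pp(v\in I)=\E q_v$ for every $v$.

The multiplier of every $u\in\NR(x)$ has conditional mean $1$. For $u\notin H_x$ this is immediate, and for $u\in H_x$ the mean is $1-q+\sum_j\pi_j(B_j-1)=1$. The weight of a vertex outside $\NR(x)$ cannot increase at step $x$. In particular, each weight is a supermartingale.

All three theorems will be deduced from the following estimate.

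\begin{proposition}\label{prop:main}
For every rule and every vertex $v$, we have $\E\bar q_v\ge(1-11\eps)L/d$.
\end{proposition}

We first show that boosts destroy little weight. This is where we reset $\gamma$ on $H_x$ and where we use the bound $M$.

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item[(i)] If $uw\in E(G)$, then $\E[p_x(u)p_x(w)]\le\beta^2$ for every $x$.
\item[(ii)] For every vertex $v$, we have $\E p_{v-1}(v)\ge(1-\eps)\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $G$ is triangle-free, $\NR(x)$ contains at most one end of the edge $uw$. At step $x$, therefore, one of the two weights does not increase and the other does not increase in conditional expectation. So their product is a supermartingale, which proves (i).

For (ii), let $x<v$ and put $D_y(x)=p_y(x)p_y(v)(1-\gamma_y(x,v))$ for $0\le y<x$. At step $x$, the weight of $v$ can lose in expectation only through the last entry of~\eqref{eq:table}. By~\eqref{eq:pi} and $q_x\le p_{x-1}(x)$,
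\begin{equation}\label{eq:loss}
\beta-\E p_{v-1}(v)\le d^{-2c}\sum_{x<v}\E D_{x-1}(x).
\end{equation}

We have $D_0(x)=0$. Consider a step $y<x$ with rate $q$, and write $\gamma=\gamma(x,v)$ and $P=p(x)p(v)$. There are three cases.
\begin{itemize}
\item Suppose that $x$ and $v$ are not both in $\NR(y)$. Then $\gamma$ is unchanged and, as in (i), the conditional expectation of $D_y(x)$ is at most $P(1-\gamma)$.
\item Suppose that both are in $\NR(y)$, but not both are in $H_y$. Then the product of their multipliers has mean $(1-q)^{-1}$, and $\gamma'=(1-q)\gamma$. The conditional expectation is $P((1-q)^{-1}-\gamma)\le P(1-\gamma+2q)$.
\item Suppose that both are in $H_y$. Then $D_y(x)=0$ unless the outcome is pass, in which case $D_y(x)=P(1-(1-q)\gamma)\le P(1-\gamma+q)$.
\end{itemize}
Summing over $y$ and then over $x$, we obtain
\[
\sum_{x<v}\E D_{x-1}(x)
\le2\sum_{y\in\NL(v)}\E\Bigl[q_y\,p_{y-1}(v)\sum_{x\in\NR(y)}p_{y-1}(x)\Bigr]
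\le2M\sum_{y\in\NL(v)}\E[p_{y-1}(y)p_{y-1}(v)].
\]
The last inequality holds because the inner sum is at most $M$ whenever $q_y>0$. By (i), the right side is at most $2Md\beta^2\le2ML\beta$. Hence~\eqref{eq:loss} is at most $2d^{-c}L^2\beta/\eps\le\eps\beta$.
\end{proof}

\subsection{A change of measure at one vertex}\label{subsec:measure}

From now until the end of the proof of Proposition~\ref{prop:main}, fix a vertex $v$, write $A=\NL(v)$, and consider only the steps $x<v$. Note that $|A|\beta\le(1-6\eps)L$.

Let $\tilde p$ be $\beta$ times the product of the multipliers of $v$ at the steps $x\in A$. The other multipliers of $v$ are at most $1$, so $\tilde p\ge p_{v-1}(v)$. Each factor has conditional mean $1$, so we may define a probability measure $\Qq$ on $\F_{v-1}$ by
\[
\frac{d\Qq}{d\Pp}=\frac{\tilde p}{\beta}.
\]
Passing from $\Pp$ to $\Qq$ multiplies the conditional probability of each outcome at a step $x\in A$ by the corresponding multiplier of $v$, and changes nothing else. We use only the following two facts about individual steps.
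\begin{enumerate}
\item[(Q1)] If $x\notin A$, then the outcome of step $x$ has the same conditional law under $\Qq$ as under $\Pp$.
\item[(Q2)] If $x\in A$, then $A\cap\NR(x)=\varnothing$, since $G$ is triangle-free. So step $x$ increases no weight in $A$, and it changes no counter in $A$ and no value of $\gamma$ within $A$.
\end{enumerate}
In particular, the weight of each $u\in A$ is a supermartingale under $\Qq$.

\begin{lemma}\label{lem:reduce}
We have $\E\bar q_v\ge\beta\bigl(\Qq(\tilde p\le h)-2\eps\bigr)$.
\end{lemma}

\begin{proof}
Write $p=p_{v-1}$ and $U=\sum_{u\in\NR(v)}p(u)$. Since $p(v)\le\tilde p$,
\[
\bar q_v\ge p(v)\1_{\{\tilde p\le h\}}-p(v)\1_{\{U>M\}}
\ge\tilde p\,\1_{\{\tilde p\le h\}}-(\tilde p-p(v))-\frac{p(v)U}{M}.
\]
The first term on the right has expectation $\beta\,\Qq(\tilde p\le h)$. By Lemma~\ref{lem:basic}, we have $\E[\tilde p-p(v)]\le\eps\beta$ and $\E[p(v)U]/M\le d^{1+c}\beta^2/M\le\eps\beta$.
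\end{proof}

The next lemma bounds the number of boosts received by $v$, and the total effect of those received by the vertices of $A$. Put
\[
Y_x=\sum_{u\in A\cap H_x}p_{x-1}(u).
\]
By (Q2), we have $Y_x=0$ for $x\in A$.

\begin{lemma}\label{lem:boosts}
We have $\Qq(b_{v-1}(v)=r)\le\eps$ and $\E_{\Qq}\sum_{x<v}q_xY_x\le rL$.
\end{lemma}

\begin{proof}
The counter $b(v)$ increases only when a boost occurs at a step $x$ with $v\in H_x$. In that case $x\in A$, and each $u\in A$ with $u>x$ has multiplier $\gamma(x,u)$. The total weight of $A$ then drops by $\sigma(x,v)>\delta L$. Together with (Q1) and (Q2), this shows that
\[
\sum_{u\in A}p_x(u)+\delta L\,b_x(v)
\]
is a supermartingale under $\Qq$. Its initial value is at most $L$, so $\E_{\Qq}b_{v-1}(v)\le1/\delta$. The first bound follows from Markov's inequality and $\delta r=1/\eps$.

Now fix $u\in A$ and consider the nonnegative process $p_x(u)(r-b_x(u))$. At a step $x$ with $u\notin H_x$, it does not increase in conditional expectation under $\Qq$. At a step with $u\in H_x$, we have $x\notin A$. By (Q1) and~\eqref{eq:pi}, its conditional expectation then decreases by $p(u)\sum_j\pi_jB_j\ge q_xp(u)$. Therefore
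\[
\E_{\Qq}\sum_{x<v}q_x\,p_{x-1}(u)\1_{\{u\in H_x\}}\le r\beta.
\]
Summing over $u\in A$ gives the second bound.
\end{proof}

\section{Triangle-free graphs: Proofs of Theorems~\ref{thm:alpha} and~\ref{thm:fractional}}\label{sec:main}

We keep the notation of Section~\ref{subsec:measure}. Call $x\in A$ \emph{light} if $\sigma(x,v)\le\delta L$, and let
\[
\Lambda_x=\sum_{\substack{y\in A,\ y\le x\\y\text{ light}}}q_y,\qquad\Lambda=\Lambda_{v-1}.
\]
As long as $b(v)<r$, the weight of $v$ grows only through boosts and at light steps. Boosts were handled in Lemma~\ref{lem:boosts}, so our task is to bound the upper tail of $\Lambda$.

\subsection{An exponential supermartingale}

Let $\eta=\eps^{-2}/L$ and $A_x=\{u\in A:u>x\}$. For $T\subseteq A_x$, define
\[
W_x(T)=\prod_{u\in T}\eta\,p_x(u)\prod_{\{u,w\}\subseteq T}\gamma_x(u,w),
\qquad
Z_x=\sum_{T\subseteq A_x}W_x(T).
\]
Then $Z_{v-1}=1$, and Lemma~\ref{lem:gas} gives
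\begin{equation}\label{eq:Z0}
Z_0\le\exp\bigl((1-6\eps)\eta L\bigr).
\end{equation}

We begin with the steps in $A$, at which $Z_x$ falls by enough to pay for the growth of $\Lambda_x$.

\begin{lemma}\label{lem:inside}
If $x\in A$, then $Z_x\exp((1-\eps)\eta\Lambda_x)\le Z_{x-1}\exp((1-\eps)\eta\Lambda_{x-1})$.
\end{lemma}

\begin{proof}
Let $Z^-=\sum_{T\subseteq A_x}W_{x-1}(T)$. By (Q2), we have $Z_x\le Z^-\le Z_{x-1}$. This proves the lemma when $x$ is not light.

If $x$ is light, then $\eta\sigma(x,v)\le\eta\delta L=\eps/2$. Since $p_{x-1}(x)\ge q_x$, Lemma~\ref{lem:gas} yields
\[
Z_{x-1}\ge Z^-\bigl(1+(1-\eps/2)\eta q_x\bigr)\ge Z_x\exp\bigl((1-\eps)\eta q_x\bigr).
\]
The last inequality uses $\eta q_x\le\eps$ and $\log(1+z)\ge z(1-z/2)$ for $z\ge0$.
\end{proof}

We turn to the steps outside $A$. Call a boost of level $j$ at step $x$ \emph{large} if $\eta B_jY_x>1$, and let $\mathcal B_x$ be the event that step $x$ is a large boost. Put
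\[
\theta_x=\frac{4\eta}{m}\,q_xY_x.
\]
This quantity is $\F_{x-1}$-measurable. For $x\in A$, we have $\theta_x=0$ and $\mathcal B_x=\varnothing$. The factor $1/m$ in $\theta_x$ is what we gain from the random level of a boost.

\begin{lemma}\label{lem:outside}
If $x\notin A$, then
\[
\Qq(\mathcal B_x\mid\F_{x-1})\le\theta_x
\qquad\text{and}\qquad
\E_{\Qq}\bigl[Z_x\1_{\mathcal B_x^c}\mid\F_{x-1}\bigr]\le e^{\theta_x}Z_{x-1}.
\]
\end{lemma}

\begin{proof}
By (Q1), we may use the probabilities in Algorithm~\ref{alg:main}. Write $q=q_x$ and $y_j=\eta B_jY_x$. Each $y_j$ is twice the previous one, so $\sum_{j:y_j\le1}y_j\le2$ and $\sum_{j:y_j>1}1/y_j\le2$. By~\eqref{eq:pi}, we have $\pi_jy_j\le2\eta qY_x/m=\theta_x/2$. Hence
\begin{equation}\label{eq:dyadic}
\sum_{j:y_j>1}\pi_j\le\theta_x
\qquad\text{and}\qquad
\sum_{j:y_j\le1}\pi_jy_j^2\le\theta_x.
\end{equation}
The first of these is the first assertion of the lemma.

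Since $A_x=A_{x-1}$, we can compare $Z_x$ with $Z_{x-1}$ term by term. Fix $T\subseteq A_x$. If $T$ is disjoint from $\NR(x)$, then $W'(T)\le W(T)$. Otherwise choose $u_0\in T\cap\NR(x)$, taking $u_0\in H_x$ if possible. Every other vertex $u\in T\cap(\NR(x)\setminus H_x)$ has multiplier at most $(1-q)^{-1}$, while $\gamma'(u_0,u)=(1-q)\gamma(u_0,u)$. These two factors cancel in $W'(T)$. The vertices of $T\setminus\NR(x)$ have multipliers at most $1$.

Suppose first that $|T\cap H_x|\le1$. No value of $\gamma$ within $T$ is reset, so $W'(T)$ is at most $W(T)$ times the multiplier of $u_0$. Its conditional expectation is therefore at most $W(T)$.

Now suppose that $|T\cap H_x|\ge2$. If the outcome is select or pass, then $W'(T)\le W(T)$. If it is a boost of level $j$, we perform the cancellation above and bound all remaining factors $\gamma$ that involve a vertex of $H_x$ by $1$. This gives
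\[
W'(T)\le W(T\setminus H_x)\prod_{u\in T\cap H_x}\eta B_jp(u).
\]
The sum of the right side over all such $T$ is at most $Z_{x-1}\sum_{i\ge2}y_j^i/i!$. When $y_j\le1$, this is at most $Z_{x-1}y_j^2$.

Combining the cases and using~\eqref{eq:dyadic}, we obtain
\[
\E_{\Qq}\bigl[Z_x\1_{\mathcal B_x^c}\mid\F_{x-1}\bigr]
\le Z_{x-1}\Bigl(1+\sum_{j:y_j\le1}\pi_jy_j^2\Bigr)\le e^{\theta_x}Z_{x-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:tail}
We have $\Qq(\Lambda>(1-4\eps)L)\le2\eps$.
\end{lemma}

\begin{proof}
Let $\Theta=\sum_{x<v}\theta_x$ and $\mathcal B=\bigcup_{x<v}\mathcal B_x$. By Lemma~\ref{lem:boosts} and~\eqref{eq:constants},
\[
\E_{\Qq}\Theta\le\frac{4\eta rL}{m}=\frac\eps2.
\]
Thus $\Qq(\Theta>1)\le\eps/2$, and Lemma~\ref{lem:outside} gives $\Qq(\mathcal B)\le\eps/2$.

By Lemmas~\ref{lem:inside} and~\ref{lem:outside}, the process
\[
Z_x\exp\Bigl((1-\eps)\eta\Lambda_x-\sum_{y\le x}\theta_y\Bigr)\prod_{y\le x}\1_{\mathcal B_y^c}
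\qquad(0\le x<v)
\]
is a nonnegative supermartingale under $\Qq$. Consider the event that $\Lambda>(1-4\eps)L$, that $\Theta\le1$, and that $\mathcal B$ does not occur. On this event, the final value of the process is at least $\exp((1-5\eps)\eta L-1)$. By~\eqref{eq:Z0} and Markov's inequality, the event has $\Qq$-probability at most
\[
\exp(1-\eps\eta L)=e^{1-1/\eps}\le\eps.
\]
Adding the three probabilities proves the lemma.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemmas~\ref{lem:boosts} and~\ref{lem:tail}, with $\Qq$-probability at least $1-3\eps$ we have both $b_{v-1}(v)<r$ and $\Lambda\le(1-4\eps)L$. Suppose that this happens. Then $v\in H_x$ for every $x\in A$ that is not light. At these steps the multiplier of $v$ is at most $1$, except for fewer than $r$ boosts. At a light step it is at most $(1-q_x)^{-1}\le\exp((1+2h)q_x)$. Since $2cr=\eps/2$, we get
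\[
\tilde p\le\beta B_m^r\,e^{(1+2h)\Lambda}
\le\frac Ld\cdot2^{mr}d^{\eps/2}\cdot d^{1-4\eps}e^{2hL}\le d^{-\eps}=h
\]
for large $d$. Lemma~\ref{lem:reduce} now gives $\E\bar q_v\ge(1-5\eps)\beta\ge(1-11\eps)L/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fractional}]
Run Algorithm~\ref{alg:main} with $q_x=\bar q_x$ at every step. By Proposition~\ref{prop:main}, each vertex lies in $I$ with probability at least $(1-11\eps)L/d$. Hence $\chif(G)\le d/((1-11\eps)L)$. Since $\eps$ may be taken arbitrarily small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alpha}]
Take $c$ from Theorem~\ref{thm:fractional}, applied with $\eps/2$. The graph $G$ has at most $dn$ edges, so at most $2d^{-c}n$ of its vertices have degree greater than $d^{1+c}$. Let $G'$ be obtained by deleting them. For large $d$,
\[
\alpha(G)\ge\frac{|V(G')|}{\chif(G')}\ge\frac{1-2d^{-c}}{1+\eps/2}\cdot\frac{n\log d}{d}\ge(1-\eps)\frac{n\log d}{d}.\qedhere
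\]
\end{proof}

\section{List coloring: Proof of Theorem~\ref{thm:list}}\label{sec:list}

We return to the parameters~\eqref{eq:constants} and~\eqref{eq:parameters}. Suppose that $n\le\exp(d^c)$ and that each vertex $x$ has a list $\Li(x)$ of $k\ge(1+16\eps)d/L$ colors. It suffices to find a proper coloring from these lists.

\subsection{Coupling the colors}

We run one copy of Algorithm~\ref{alg:main} on $G$ for each color $a$, and we mark its quantities with a superscript $a$. At step $x$, let
\[
s_x=\sum_{a\in\Li(x)}\bar q_x^{\,a}.
\]
If $s_x<1$, we say that $x$ \emph{fails}, and every copy uses the rate $0$. Otherwise, copy $a$ uses the rate $q^a=\bar q_x^{\,a}/s_x$ if $a\in\Li(x)$, and the rate $0$ if $a\notin\Li(x)$. These rates sum to $1$. We choose one color, taking $a$ with probability $q^a$, and the outcome in that copy is select. The other copies draw their outcomes independently, each conditioned on its outcome not being select.

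Given the past, each copy makes a step of Algorithm~\ref{alg:main} with a rate $q^a\le\bar q_x^{\,a}$. Each copy produces an independent set, and a vertex that does not fail is selected by exactly one color of its list. So it remains to show that, with positive probability, no vertex fails.

\subsection{Completion of the proof}

Fix a vertex $v$. We measure the prospects of a single copy by the least expected value of $\bar q_v$ that later choices of rates could produce. For a state $\xi$, let $f_{v-1}(\xi)$ be the value of $\bar q_v$ computed from $\xi$. For $x=v-1,\ldots,1$ in turn, let
\[
f_{x-1}(\xi)=\inf_{0\le q\le\bar q_x}\E f_x(\xi'),
\]
where $\bar q_x$ is computed from $\xi$, and $\xi'$ is the random state obtained from $\xi$ by step $x$ with rate $q$. All these functions take values in $[0,h]$.

Let $\xi_0$ be the initial state. By choosing a nearly minimizing rate at each step, we obtain rules for which $\E\bar q_v$ is arbitrarily close to $f_0(\xi_0)$. Proposition~\ref{prop:main} therefore gives
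\begin{equation}\label{eq:f0}
kf_0(\xi_0)\ge(1+16\eps)(1-11\eps)\ge1+3\eps.
\end{equation}
Let $\xi_x^a$ be the state of copy $a$ after step $x$. For $0\le x<v$, put
\[
g_x^a=1-\frac{\eps}{h}f_x(\xi_x^a)\in[1-\eps,1],
\qquad
X_x=\prod_{a\in\Li(v)}\sqrt{g_x^a}.
\]
By the definition of $f_{x-1}$, each $g_x^a$ is a supermartingale in the coupled process. The square roots absorb the dependence between the copies.

\begin{lemma}\label{lem:colors}
The process $X_x$ is a supermartingale.
\end{lemma}

\begin{proof}
Condition on everything before step $x$. Let $C_a$ be the mean of $g_x^a$ given that copy $a$ does not select $x$. Write $C_a(1+u_a)^2$, with $u_a>-1$, for the value of $g_x^a$ when it does. Both numbers lie in $[1-\eps,1]$, so $|u_a|\le1$. The supermartingale property of $g_x^a$ reads
\[
C_a\bigl(1+q^a(2u_a+u_a^2)\bigr)\le g_{x-1}^a.
\]
We have $e^z\le1+z+z^2$ for $|z|\le1$, and $q^a\le h\le1/4$. Hence $e^{2q^au_a}\le1+q^a(2u_a+u_a^2)$, and so $\sqrt{C_a}\,e^{q^au_a}\le\sqrt{g_{x-1}^a}$.

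At most one copy selects $x$, and the others are independent given which one it is. By concavity of the square root, the conditional expectation of $X_x$ is at most
\[
\Bigl(1+\sum_{a\in\Li(v)}q^au_a\Bigr)\prod_{a\in\Li(v)}\sqrt{C_a}
\le\prod_{a\in\Li(v)}\sqrt{C_a}\,e^{q^au_a}\le X_{x-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
For $0\le z\le\eps$, we have $e^{-(1+2\eps)z}\le1-z\le e^{-z}$. By~\eqref{eq:f0}, it follows that $X_0\le\exp(-(1+3\eps)\eps/(2h))$. If $v$ fails, then $\sum_{a\in\Li(v)}f_{v-1}(\xi_{v-1}^a)=s_v<1$, and so $X_{v-1}\ge\exp(-(1+2\eps)\eps/(2h))$. Lemma~\ref{lem:colors} and Markov's inequality give
\[
\Pp(v\text{ fails})\le\exp\left(-\frac{\eps^2}{2h}\right)=\exp\left(-\frac{\eps^2d^{\eps}}{2}\right).
\]
Since $n\le\exp(d^c)$ and $c<\eps$, the expected number of failing vertices is less than $1$ for large $d$. Thus $\chi_\ell(G)\le\lceil(1+16\eps)d/L\rceil$. As $\eps$ may be taken arbitrarily small, this proves the theorem.
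\end{proof}

\section{Sharpness: Proof of Proposition~\ref{prop:sharp}}\label{sec:sharp}

We spread a random graph of average degree about $2d$ along a long interval, so that about half of the neighbors of each vertex precede it. The usual first moment bound on the independence number, as in~\cite{Bollobas}, survives this change. Random structures of this shape are known as spatially coupled; see Hassani, Macris, and Urbanke~\cite{HMU}.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $w=d^{g+1}$, $N=dw$, and $D=d-d^{2/3}$. Form a random graph $\Gamma$ on $\{1,\ldots,N\}$ by joining each pair $i<j$ independently with probability
\[
p_{ij}=\frac{2D}{w^2}\max\{w-(j-i),0\}.
\]
The expected number of earlier neighbors of a vertex is at most $D$, and the same holds for later neighbors. By~\eqref{eq:chernoff}, the probability that one of these two numbers exceeds $d$ is $o(1)$. The expected number of cycles of length at most $g$ through a given vertex is at most
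\[
\sum_{i=3}^g(2d)^{i-1}\cdot\frac{2d}{w}=o(1).
\]
Delete all vertices that have more than $d$ neighbors on one side or that lie on such a cycle. With probability $1-o(1)$, we delete $o(N)$ vertices. The remaining graph is $d$-degenerate, has maximum degree at most $2d$, and has girth greater than $g$.

It remains to bound $\alpha(\Gamma)$. Let $S$ be a set of $s=\lceil N\log d/d\rceil$ vertices. Fewer than $N+w$ intervals $J$ of $w$ consecutive integers meet $\{1,\ldots,N\}$. Each vertex lies in $w$ of them, and each pair $i<j$ lies in $\max\{w-(j-i),0\}$ of them. By the Cauchy--Schwarz inequality,
\[
\sum_{\substack{i,j\in S\\i<j}}p_{ij}
=\frac{D}{w^2}\sum_J\bigl(|S\cap J|^2-|S\cap J|\bigr)
\ge\frac{Ds^2}{N+w}-\frac{Ds}{w}
\ge s(\log d-1)
\]
for large $d$. Hence the expected number of independent sets of size $s$ is at most
\[
\left(\frac{eN}{s}\right)^se^{-s(\log d-1)}\le\left(\frac{e^2}{\log d}\right)^s=o(1).
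\]
So with probability $1-o(1)$ the remaining graph has $(1-o(1))N$ vertices and independence number less than $s$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Theorem~\ref{thm:alpha} extends to graphs with few triangles by the standard method of random sampling. Dhawan, Nguyen, and Rathi~\cite{DNR} proved that $\chif(G)\le(8+o(1))d/\log f$ for the graphs in the next statement, and they conjectured that $8$ can be replaced by $2$. We obtain the independence bound that their conjecture predicts.

\begin{corollary}\label{cor:sparse}
Let $f\le d^2+1$, and let $G$ be a graph on $n$ vertices with a $d$-degeneracy ordering in which every set $\NL(v)$ spans at most $d^2/f$ edges. Then, as $f\to\infty$,
\[
\alpha(G)\ge(1-o(1))\frac{n\log f}{2d}.
\]
\end{corollary}

\begin{proof}
Let $t=\sqrt f/\log f$, and keep each vertex independently with probability $t/d$. Then discard each kept vertex that has more than $t+t^{2/3}$ kept earlier neighbors, or two adjacent kept earlier neighbors. Given that a vertex is kept, the first event has probability $o(1)$ by~\eqref{eq:chernoff}, and the second has probability at most $t^2/f=o(1)$. Hence $G$ has a triangle-free $\lfloor t+t^{2/3}\rfloor$-degenerate induced subgraph on at least $(1-o(1))nt/d$ vertices. By Theorem~\ref{thm:alpha}, this subgraph has an independent set of size at least $(1-o(1))n\log t/d$.
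\end{proof}

We have not settled Conjecture~\ref{conj:MS} for graphs of unrestricted maximum degree $\Delta$. Our boosts must have size at least about $\Delta/d$ in order to destroy little weight, and a vertex can afford such boosts only when $\Delta\le d^{1+o(1)}$. The bound on the number of vertices in Theorem~\ref{thm:list} is of a different nature, since it is used only for a union bound. Removing it would give a sharp form of Molloy's theorem in terms of degeneracy.

\begin{question}
Does every $d$-degenerate triangle-free graph of maximum degree $O(d)$ have chromatic number at most $(1+o(1))d/\log d$?
\end{question}

\end{document}
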